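\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\let\le=\leqslant
\let\ge=\geqslant
\def\CC{\mathbb C}\def\NN{\mathbb N}\def\ZZ{\mathbb Z}\def\QQ{\mathbb Q}\def\PP{\mathbb P}
\def\Qbar{\overline{\QQ}}
\def\D{\mathcal D}\def\J{\mathcal J}\def\OO{\mathcal O}\def\HH{\mathcal H}
\def\M{\mathcal M}\def\U{\mathcal U}
\def\ord{\operatorname{ord}}\def\Ker{\operatorname{Ker}}\def\Res{\operatorname{Res}}
\def\res{\operatorname{res}}\def\gr{\operatorname{gr}}\def\Prim{\operatorname{Prim}}
\def\dR{\mathrm{dR}}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Poles of \ $\int_X|f_1|^{2s_1}\cdots|f_r|^{2s_r}\,\square$ \ and periods}
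\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f_1,\dots,f_r$ be regular functions on a smooth variety of dimension $n$, with arbitrary singularities. The Bernstein--Sato equations attach two integers $\omega\le\nu$ to each possible polar hyperplane of $\int|f_1|^{2s_1}\cdots|f_r|^{2s_r}\square$. The order of the pole is at most $\nu$, and it can equal $\nu$ only if $\omega=\nu$. We prove that the order is $\nu$ whenever $\nu\ge n-1$. Assuming Grothendieck's period conjecture, we prove that $\omega=\nu$ is always sufficient for functions with algebraic coefficients; this determines all poles and their orders when $n\le3$ or when the monodromy is semisimple. Conversely, we show that this sufficiency implies a case of the period conjecture for every smooth projective hypersurface.
\end{abstract}

\maketitle

\section*{Introduction}

Let $F=(f_1,\dots,f_r)$ be regular functions on a smooth complex variety $X$ of dimension $n$. The current valued function
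$$Z_F(s)=\int_X|f_1|^{2s_1}\cdots|f_r|^{2s_r}\,\square$$
extends meromorphically to $\CC^r$, and the Bernstein--Sato equations give a list of the hyperplanes that may be polar. To decide which of them really are is the complex form of a problem of Gelfand. For $r=1$, Barlet \cite{B84} proved that every eigenvalue of the monodromy produces poles. For $r=2$, Barlet and Maire \cite{BM09} gave geometric conditions that produce oblique polar lines. Budur, Shi and Zuo \cite{BSZ} have since determined the polar hyperplanes for every $r$, up to translation by $\ZZ^r$.

The exact position of the poles has mostly been studied for $r=1$. Loeser \cite{Lo} showed that the roots of the Bernstein polynomial are poles for reduced plane curves and for quasi-homogeneous isolated singularities, and he asked whether this is always so. Davis, L\H orincz and Yang \cite{DLY} proved it for the largest non-trivial root, and gave a counterexample in general. L\H orincz and Yang \cite{LY} then determined the poles and their orders apart from finitely many candidates. These exceptions lie among the roots and their first translates, which is where Loeser's question is asked.

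In this paper we fix a hyperplane $H$ and do not allow it to be translated. The functional equations attach to $H$ two integers $\omega\le\nu$ (Definition \ref{Def:inv}), introduced for $r=1$ in \cite{LY}. The order $\ord_HZ_F$ of the pole is at most $\nu$, and it is less than $\nu$ if $\omega<\nu$. This is the obstruction behind the counterexample of \cite{DLY}. We ask whether it is the only one, that is, whether
\begin{equation}\tag{C}
\omega=\nu\quad\Longrightarrow\quad\ord_HZ_F=\nu .
\end{equation}
The answer turns out to be arithmetic. With no hypothesis on $r$ or on the singularities, we prove the following.
\begin{enumerate}
\item If $\nu\ge n-1$, then $\ord_HZ_F=\omega=\nu$ (Theorem \ref{Thm:high}). This settles the problem for any number of plane curves. The bound $n-1$ is optimal.
\item Grothendieck's period conjecture implies (C) for all $X$ and $F$ defined over $\Qbar$ (Theorem \ref{Thm:main}). It then follows that $\ord_HZ_F=\omega$ if $n\le3$, or if the monodromy has no Jordan block of size $\ge3$.
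\item Conversely, if (C) holds over $\Qbar$, then $\int_Vv\wedge\bar v\ne0$ for every smooth projective hypersurface $V$ over $\Qbar$ and every non-zero primitive class $v$ in its middle algebraic de Rham cohomology (Theorem \ref{Thm:converse}).
\end{enumerate}
Thus the general answer (2) is conditional, and (3) shows that some transcendence input cannot be avoided. We do not obtain a full equivalence, because (2) uses the periods of all projective varieties and (3) recovers those of hypersurfaces only. Nor do we determine the exact order when $\omega<\nu$ and $\nu\ge2$.

The leading polar coefficient of $Z_F$ is the value $S(u,u)$ of a Hermitian pairing on a section $u$ of a Hodge module. The method of \cite{Lo} and \cite{DLY} rests on the positivity of $S$ on the first step of the Hodge filtration. In general $u$ has components of several Hodge types, which contribute with opposite signs. We use instead the fact that $u$ is defined over the field of coefficients. A cancellation between Hodge types is then an algebraic relation between periods, and it is a relation that the Mumford--Tate group does not preserve.

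\section{Polar structure of \ $\int_X|F|^{2s}\,\square$}

Throughout, $k$ is an algebraically closed subfield of $\CC$ over which $X$ and $F$ are defined. We extend scalars to $\CC$ without changing the notation. The problem being local, we take $X$ affine and connected, with a nowhere vanishing $n$-form $dx$ that identifies left and right $\D_X$-modules. Put $f=f_1\cdots f_r\ne0$, $F^s=f_1^{s_1}\cdots f_r^{s_r}$ and $\mathbf 1=(1,\dots,1)$.

By Sabbah \cite{Sab} and Gyoja \cite{Gy} there is a relation
\begin{equation}\label{E:BS}
B(s)F^s\in\D_X[s]\,fF^s ,
\end{equation}
where $B$ is a product of factors $\langle a\mid s\rangle+c$ with $a\in\NN^r\setminus\{0\}$ and $c\in\QQ_{>0}$. The poles of $Z_F$ lie in the locally finite union of hyperplanes
$$\mathcal A=\bigcup_{j\in\ZZ}\{B(s+j\mathbf 1)=0\}.$$

Fix $H=\{\ell=0\}$, where $\ell=\langle a\mid s\rangle+c$ with $a$ and $c$ as above. Let $R$ be the localization of $k[s]$ at the prime ideal $(\ell)$, and let $\J=(\OO_X[1/f]\otimes R)F^s$. Only finitely many of the polynomials $B(s+j\mathbf 1)$ are divisible by $\ell$. Hence, by (\ref{E:BS}), the submodule $(\D_X\otimes R)f^jF^s$ is equal to $\J$ for $j\ll0$, and is independent of $j$ for $j\gg0$. Call the latter submodule $\J_!$, and put
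$$\Psi=\J/\J_!,\qquad u=\text{the class of }F^s\text{ in }\Psi .$$
A power of $\ell$ kills $\Psi$. For $r=1$ and $\ell=s+\alpha$, this is the module of nearby cycles of $f$ for the eigenvalue $e^{-2i\pi\alpha}$, and $\ell$ acts as the logarithm of the unipotent part of the monodromy, up to a constant factor.

\begin{Def}\label{Def:inv}
We put
$$\nu=\min\{i\ge0\mid\ell^iu=0\},\qquad\omega=\min\{i\ge0\mid\ell^iu\in\ell^{i+1}\Psi\}.$$
\end{Def}

So $\nu$ is the least $i$ for which $\ell^iF^s=Pf^jF^s$ has a solution $P\in\D_X\otimes R$ when $j\gg0$, and $\omega$ is the least $i$ for which it has a solution modulo $\ell^{i+1}\J$. Both are unchanged by extension of $k$. We have $\nu>0$ if and only if one of the hyperplanes $H+j\mathbf 1$, $j\in\NN$, lies in the zero set of the Bernstein--Sato ideal. For $r=1$ these are the invariants $\nu_{1,\alpha}$ and $\omega_{1,\alpha}$ of \cite{LY}.

For $w,w'\in\J$, the product $w\overline{w'}$ (conjugation being taken for real $s$) is a distribution on $X$ that depends meromorphically on $s$. It is $\D_X$-linear in $w$ and $\overline{\D}_X$-linear in $w'$. For large $j$, the product of $f^jF^s$ with $\overline{f^{-i}F^s}$ is a continuous function when $s$ is near a given point of $H$. Therefore
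\begin{equation}\label{E:nopole}
w\overline{w'}\text{ has no pole along }H\text{ if }w\text{ or }w'\text{ belongs to }\J_! .
\end{equation}

For $r=1$ the next statement is known; see \cite[Theorem 1.2]{DLY} and \cite{LY}.

\begin{Prop}\label{Prop:bound}
We have $\ord_HZ_F\le\nu$, and $\ord_HZ_F<\nu$ if $\omega<\nu$.
\end{Prop}

\begin{proof}
The first assertion follows from (\ref{E:nopole}). If $\omega<\nu$, there is $w\in\J$ with $\ell^{\nu-1}F^s-\ell^\nu w\in\J_!$. Then (\ref{E:nopole}) applies to both terms on the right of
$$\ell^{\nu-1}F^s\overline{F^s}=(\ell^{\nu-1}F^s-\ell^\nu w)\,\overline{F^s}+w\,\overline{\ell^\nu F^s}.\qedhere$$
\end{proof}

As in \cite{BSZ}, we pass to one function by restricting $s$ to a line. We have to check that this preserves the two invariants.

\begin{Lem}\label{Lem:line}
There exist $b\in(\NN^*)^r$ and $\alpha\in\QQ_{>0}$ such that the function $h=F^b$ has at $-\alpha$ the same invariants $\nu$ and $\omega$ as $F$ along $H$, and $\ord_{-\alpha}Z_h\le\ord_HZ_F$.
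\end{Lem}

\begin{proof}
The points $p=-\alpha b$ of $H$ form a non-empty open subset of $H(\QQ)$. We choose $p$ on no other hyperplane of $\mathcal A$, and outside a proper Zariski closed subset of $H$ specified below. Since $Z_h(\sigma)=Z_F(\sigma b)$, and the line $\CC b$ is transverse to $H$, the inequality between the orders holds.

Let $R'$ be the local ring of this line at $p$. For large $j$ put
$$M=\D_X[s]f^{-j}F^s\big/\D_X[s]f^jF^s,$$
so that $M\otimes R=\Psi$. We have $B(p+i\mathbf 1)\ne0$ for $|i|\ge j$. Hence the localizations at $p$ of the numerator and of the denominator do not change when $j$ grows. It follows that $M\otimes R'$ is the module $\Psi$ of $h$ at $-\alpha$. The relations $\ell^\nu u=0$ and $\ell^\omega u\in\ell^{\omega+1}M$ hold after inverting a polynomial prime to $\ell$, so they hold in $M\otimes R'$ for general $p$.

It remains to see that $\ell^{\nu-1}u\in M$ (if $\nu>0$) and $\ell^{\omega-1}u\in M/\ell^\omega M$ (if $\omega>0$) stay non-zero. Let $q\in Q$ be either of these, and put $Q'=\D_X[s]q$ and $Q''=Q/Q'$. Near a general point of $H$, a power of $\ell$ kills $Q'$ and $Q''$. Their $\ell$-adic graded pieces are finitely generated over $\D_X\otimes\OO_H$, so by generic freeness they are free over $\OO_H$ near $p$. Moreover $Q'/\ell Q'\ne0$ there. By transversality, $\operatorname{Tor}_1(Q'',R')=0$ and $Q'\otimes R'\ne0$. Hence $q$ is not zero in $Q\otimes R'$.
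\end{proof}

\section{Pullback to a resolution}\label{sect:pullback}

In this section $r=1$ and $\ell=s+\alpha$. We write $N$ for the action of $\ell$ on $\Psi$, and $W$ for its monodromy filtration centred at $0$. For $m\ge1$ put
$$P_m=P_m(\Psi)=\Ker N^m\big/\big(\Ker N^{m-1}+N\Ker N^{m+1}\big).$$
This is the primitive part of $\gr^W_{m-1}\Psi$. For $w,w'\in\Ker N^m$, let $S_m(w,w')$ be the coefficient of $(s+\alpha)^{-m}$ in $w\overline{w'}$. By (\ref{E:nopole}), this defines a distribution valued pairing on $P_m$. If $\nu=m$, the definitions give
\begin{equation}\label{E:dict}
\omega=m\iff u\ne0\text{ in }P_m,\qquad\ord_{-\alpha}Z_f=m\iff S_m(u,u)\ne0 .
\end{equation}

We use Saito's direct image theorem \cite[\S5.3]{Sai}, in the version with Hermitian pairings of \cite[Chapter 14]{SS}. Let $\pi:Y\to X$ be projective, with $Y$ smooth of pure dimension and canonical sheaf $K_Y$. Let $L$ be the class of a $\pi$-ample line bundle. Then $\pi_+K_Y$ is the direct sum of its cohomology modules. These are semisimple pure Hodge modules, and they decompose according to strict support. The direct image $S_Y$ of the pairing $\eta\wedge\bar\eta'$ is, up to a constant, a polarization of
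$$\Prim(Y/X)=\Ker\big(L:\HH^0\pi_+K_Y\to\HH^2\pi_+K_Y\big).$$
The Hodge filtration of $\HH^0\pi_+K_Y$ begins with the subsheaf $\pi_*K_Y$.

\begin{Prop}\label{Prop:embed}
There exist $\pi:Y\to X$ and $L$ as above, with $Y$ of pure dimension $n-m$ (possibly empty), and an injective morphism of $\D_X$-modules $\iota:P_m\to\Prim(Y/X)$, all defined over $k$, such that:
\begin{enumerate}[(a)]
\item $\iota(P_m)$ is a complex Hodge submodule;
\item $S_m$ is a non-zero constant multiple of $\iota^*S_Y$;
\item if $N^m\Psi=0$, every section of $\iota(P_m)\cap\pi_*K_Y$ is of the form $\iota(hu)$ with $h\in\OO(X)$.
\end{enumerate}
In particular $P_m=0$ for $m>n$, that is, $N^n\Psi=0$.
\end{Prop}

\begin{proof}
Let $d$ be a denominator of $\alpha$. Extend the \'etale cover $y^d=f$ of $\{f\ne0\}$ to a projective morphism $\pi:\tilde X\to X$ over $k$, with $\tilde X$ smooth and $\operatorname{div}y=\sum e_iD_i$ supported on a simple normal crossing divisor $D$. Let $\tilde\Psi$ be the module $\Psi$ built from $y^\sigma$ at $\sigma=0$. Nearby cycles commute with projective direct images. So $\pi_+\tilde\Psi$ lies in degree $0$, and it is the sum of the nearby cycles of $f$ for the $d$-th roots of unity. Since $f^s=y^{-d\alpha}y^\sigma$ with $\sigma=d(s+\alpha)$, one summand is $\Psi$. By change of variables, the pairings given by polar coefficients correspond up to non-zero constants.

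For $|I|=m$ put $D_I=\bigcap_{i\in I}D_i$, and let $Y$ be the disjoint union of the $D_I$. The residue of logarithmic forms identifies $P_m(\tilde\Psi)$ with the direct image of $K_Y$ in $\tilde X$, as a Hodge module up to a Tate twist (see \cite{Sai}, or \cite{Ch} for non-reduced divisors). If $\eta$ and $\eta'$ are $n$-forms with logarithmic poles along the $D_i$, $i\in I$, the coefficient of $\sigma^{-m}$ in $\int|y|^{2\sigma}\varphi\,\eta\wedge\bar\eta'$ is
$$\frac{c_{n,m}}{\prod_{i\in I}e_i}\int_{D_I}\varphi\,\Res\eta\wedge\overline{\Res\eta'},\qquad c_{n,m}\ne0 .$$
We divide the residue along $D_I$ by $(\prod_{i\in I}e_i)^{1/2}\in k$. The identification is then isometric up to a constant.

Consider the weight spectral sequence, with $E_1=\bigoplus_{i,j}\HH^i\pi_+\gr_j^W\tilde\Psi$. It is defined over $k$, and so are the operators $N$ and $L$ on it. The proof of the direct image theorem shows the following (\cite[4.2.2 and 5.3.4]{Sai}, \cite[4.5]{GN}, \cite[Chapter 14]{SS}). The term $(E_1,N,L,d_1)$ is a polarized differential bigraded Hodge--Lefschetz module. We have $E_2=\gr^W\pi_+\tilde\Psi$, where $W$ is the monodromy filtration, and the pairings correspond. Finally, every class of $E_2$ that is primitive for $N$ and $L$ has a $d_1$-closed representative that is primitive for $N$ and $L$.

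Here $L=0$ on $E_2$. We therefore get a surjective morphism of Hodge modules
$$\Prim(Y/X)\cap\Ker d_1\longrightarrow P_m(\pi_+\tilde\Psi),$$
defined over $k$ and compatible with the pairings. Its kernel is an isotropic Hodge submodule of a polarized Hodge module, so it is zero. Let $\iota$ be the restriction of the inverse to $P_m(\Psi)$. Then (a) and (b) hold.

The Hodge filtration of $\tilde\Psi$ begins with $\big(K_{\tilde X}(D)/K_{\tilde X}\big)y^\sigma$, and this step induces $K_Y$ on $P_m(\tilde\Psi)$. If $N^m\Psi=0$, then $P_m$ is a quotient of $\Psi$. By strictness, a section of $\iota(P_m)\cap\pi_*K_Y$ then comes from a section of $\pi_*\big(K_{\tilde X}(D)/K_{\tilde X}\big)$. Since $R^1\pi_*K_{\tilde X}=0$, it comes from a logarithmic $n$-form on $\tilde X$. The component of this form in the summand $\Psi$ is again logarithmic, and it is equal to $hf^{-\alpha}dx$ with $h\in\OO(X)[1/f]$. Along a component of $\{f=0\}$ of multiplicity $e$, we get $\ord h\ge\alpha e-1>-1$. Hence $h$ is regular, which proves (c).
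\end{proof}

\section{Existence of poles of high order}

When the variety $Y$ of Proposition \ref{Prop:embed} has dimension at most one, there are at most two Hodge types, and positivity is enough.

\begin{Thm}\label{Thm:high}
Let $k$, $F$ and $H$ be arbitrary. If $\nu\ge n-1$, then
$$\ord_HZ_F=\omega=\nu .$$
\end{Thm}

\begin{proof}
By Proposition \ref{Prop:bound} it is enough to find a pole of order $\nu$, and by Lemma \ref{Lem:line} we may take $r=1$. We may also assume $\nu\ge1$. We first observe:
\begin{itemize}
\item[$(*)$] if $N^m\Psi=0$ and $\iota(P_m)\cap\pi_*K_Y\ne0$, then $\ord_{-\alpha}Z_f=m$.
\end{itemize}
Indeed, a non-zero section $\eta$ of this intersection is of the form $\iota(hu)$. Up to a constant, $|h|^2S_m(u,u)$ is the direct image of the non-zero positive measure $|\eta\wedge\bar\eta|$.

Suppose $P_n\ne0$. For $m=n$ the variety $Y$ is finite, and every non-zero submodule of $\pi_+K_Y$ meets $\pi_*K_Y$. Since $N^n\Psi=0$, we get a pole of order $n$ from $(*)$. Then $\nu=n$, and we are done.

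Suppose now $P_n=0$. Then $N^{n-1}\Psi=0$ and $\nu=n-1$. For $m=n-1$ we have $P_m=\Psi/\Ker N^{m-1}$, so $u\ne0$ in $P_m$. The variety $Y$ is a curve. By $(*)$ we may assume $\iota(P_m)\cap\pi_*K_Y=0$. A submodule of $\HH^0\pi_+K_Y$ whose support has dimension one meets $\pi_*K_Y$, since at a general point of the support $\pi_*K_Y$ consists of all the sections killed by its ideal. Hence $\iota(P_m)$ has finite support. It is thus a sum of modules $\delta_x\otimes V_x$, where $V_x$ is a complex Hodge substructure of the $H^1$ of the components of $Y$ contracted to $x$. Our assumption says that $V_x^{1,0}=0$. So $V_x\subset H^{0,1}$, on which the Hermitian form is definite.

If $S_m(u,u)$ were zero, $S_m$ would vanish on $\D_Xu$. But $\iota(\D_Xu)$ contains an element $\delta_x\otimes v$ with $v\ne0$. Hence $S_m(u,u)\ne0$.
\end{proof}

\begin{Cor}
If $n=2$, then $\ord_HZ_F=\nu$ for every $H$. The polar hyperplanes of $Z_F$, oblique or not, are exactly the $H'-j\mathbf 1$, where $j\in\NN$ and $H'$ is a hyperplane in the zero set of the Bernstein--Sato ideal.
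\end{Cor}

\section{Existence of poles and the period conjecture}

Let $V$ be a smooth projective variety of pure dimension $e$ over $k$. We view the algebraic de Rham cohomology $H^e_{\dR}(V/k)$ as a $k$-subspace of $H^e(V,\CC)$, and we write $v^{p,q}$ for the Hodge components of a class $v$. Up to a power of $2i\pi$, the numbers $\int_Vv\wedge\bar v$ are single-valued periods in the sense of \cite{BD}.

\begin{Def}
The field $k$ has \emph{property} (P) if, for all such $V$ and all $v\in H^e_{\dR}(V/k)$,
$$\int_Vv\wedge\bar v=0\quad\Longrightarrow\quad\int_Vv^{p,q}\wedge\overline{v^{p,q}}=0\ \text{ for all }p,q .$$
\end{Def}

We recall Grothendieck's period conjecture (see \cite[7.5]{An} and \cite{BC}). For $V$ smooth and projective over $\Qbar$, let $\mathfrak P(V)$ be the $\Qbar$-variety of the pairs $(\theta,t)$ of the following kind: $t$ is a non-zero scalar, and $\theta$ is a graded isomorphism from the de Rham to the Betti cohomology of $V$ that sends the de Rham class of each algebraic cycle of codimension $p$ on a power of $V$ to $t^p$ times its Betti class. The comparison isomorphism $\theta_0$ gives a complex point $(\theta_0,2i\pi)$. The conjecture says that a regular function on $\mathfrak P(V)$, defined over $\Qbar$, which vanishes at this point vanishes identically.

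\begin{Lem}\label{Lem:GPC}
Grothendieck's period conjecture implies that $\Qbar$ has property \textup{(P)}.
\end{Lem}

\begin{proof}
Let $V^c$ be the complex conjugate variety, and $\kappa:V(\CC)\to V^c(\CC)$ the antiholomorphic diffeomorphism. Conjugating coefficients gives $v^c\in H^e_{\dR}(V^c/\Qbar)$, with $\kappa^*\big((v^c)^{p,q}\big)=\overline{v^{p,q}}$. The map $\kappa^*$ and the cup product are rational on Betti cohomology. Hence
$$\Phi(\theta,t)=\int_V\theta(v)\wedge\kappa^*\theta(v^c)$$
is a regular function on $\mathfrak P(V\sqcup V^c)$, defined over $\Qbar$. Its value at $(\theta_0,2i\pi)$ is $\int_Vv\wedge\bar v$. If this is zero, the conjecture gives $\Phi=0$.

For $z\in\CC^*$, let $\mu(z)$ act on $H^{p,q}$ by $z^p$. Classes of cycles have type $(p,p)$, so $(\mu(z)\theta_0,2i\pi z)$ lies in $\mathfrak P(V\sqcup V^c)$. Evaluating $\Phi$ there, we find
$$\sum_{p+q=e}z^{2p}\int_Vv^{p,q}\wedge\overline{v^{p,q}}=0\qquad\text{for all }z\in\CC^*.\qedhere$$
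\end{proof}

\begin{Thm}\label{Thm:main}
Assume that $k$ has property \textup{(P)}; for instance, assume that $k=\Qbar$ and that Grothendieck's period conjecture holds. Then, for all $X$ and $F$ defined over $k$ and for every $H$,
$$\ord_HZ_F=\nu\quad\iff\quad\omega=\nu .$$
\end{Thm}

\begin{proof}
One implication is Proposition \ref{Prop:bound}. For the other we may take $r=1$, by Lemma \ref{Lem:line}. Assume that $\omega=\nu=m\ge1$ and that the order of the pole is less than $m$. By (\ref{E:dict}) and Proposition \ref{Prop:embed}, $\D_X\iota(u)$ is a non-zero submodule of $\Prim(Y/X)$, defined over $k$, on which $S_Y$ vanishes. Let $\U$ be a simple submodule of it over $k$, and let $T$ be its support. Let $\M$ be the component of $\Prim(Y/X)$ with strict support $T$. It is the sum of the simple submodules with support $T$. As $k$ is algebraically closed, $\M$ is defined over $k$ and contains $\U$.

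We now express $\M$ through the cohomology of projective varieties. By Noether normalization there is a morphism $p:X\to A=\mathbb A^{\dim T}_k$ that is finite on $T$. Choose smooth varieties $\bar X\supset X$ and $\bar Y\supset Y$, projective over $A$, such that $\pi$ extends to $\bar\pi:\bar Y\to\bar X$ with $\bar\pi^{-1}(X)=Y$. Being finite over $A$, the set $T$ is closed in $\bar X$. Hence $\M$ is also a direct summand of the Hodge module $\HH^0\bar\pi_+K_{\bar Y}$.

Replace $A$ by a dense open subset over which $\bar Y$ is smooth, $T$ is \'etale, and $\M$ comes from a variation of Hodge structure on $T$. Let $e$ be the relative dimension of $\bar Y$. Then $p_+\M$ is a variation of Hodge structure on $A$, polarized up to a constant by $p_+S_Y$. Its subbundle $p_+\U$ is non-zero, isotropic and defined over $k$.

The Leray spectral sequence of $p\circ\bar\pi$ degenerates. So $\HH^0p_+\HH^0\bar\pi_+K_{\bar Y}$, which contains $p_+\M$, is a graded piece of the Leray filtration on the relative de Rham cohomology $\HH^e_{\dR}(\bar Y/A)$. This filtration is defined over $k$ and consists of subvariations of Hodge structure. Let $\HH'$ be the inverse image of $p_+\M$ in the corresponding step of the filtration. We obtain a surjective morphism of variations
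$$\rho:\HH'\to p_+\M,\qquad\HH'\subset\HH^e_{\dR}(\bar Y/A),$$
defined over $k$. Direct images of pairings are compatible with composition. Therefore the pullback by $\rho$ of the polarization is a non-zero constant multiple of the form $\int v\wedge\bar v'$ on the fibres of $\bar Y$.

Take a point of $A(k)$ and let $V$ be the fibre of $\bar Y$ over it. In the fibre of $p_+\U$ choose a vector $w\ne0$ defined over $k$, and lift it by $\rho$ to $v\in H^e_{\dR}(V/k)$. Then $\int_Vv\wedge\bar v=0$. By (P), every $v^{p,q}$ is isotropic, and hence so is every $w^{p,q}=\rho(v^{p,q})$. A polarization is definite on each Hodge type, so $w=0$. This is a contradiction.
\end{proof}

\begin{Cor}\label{Cor:exact}
Assume that $k$ has property \textup{(P)}. If $n\le3$, or if $\ell^2\Psi=0$, then
$$\ord_HZ_F=\omega .$$
If $\ell\Psi=0$, then $H$ is polar if and only if one of the $H+j\mathbf 1$, $j\in\NN$, lies in the zero set of the Bernstein--Sato ideal.
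\end{Cor}

\begin{proof}
If $\nu\le1$, Theorem \ref{Thm:main} gives $\ord_HZ_F=\omega$. If $\nu\ge2$ and $n\le3$, apply Theorem \ref{Thm:high}. If $\nu\ge2$ and $\ell^2\Psi=0$, then $\omega=\nu=2$ and Theorem \ref{Thm:main} applies. Finally, $\ell\Psi=0$ forces $\omega=\nu$.
\end{proof}

\begin{Rem}
In particular, under the period conjecture, Loeser's question has a positive answer for every polynomial over $\Qbar$ whose nearby cycles have semisimple monodromy.
\end{Rem}

\section{Periods as residues}

In this section we go in the opposite direction, and construct a polynomial from a de Rham class. We begin with a formula for the residues of a semi-quasi-homogeneous function.

Let $f_0$ be quasi-homogeneous of weight $1$, for positive rational weights, with an isolated singularity at $0$. For a quasi-homogeneous polynomial $Q$, let $\delta(Q)$ be the weight of $Q\,dx$. For any polynomial $Q$, let $Q_a$ be its component with $\delta=a$. Let $\chi$ be a cutoff function equal to $1$ near $0$. If $\delta(Q)=a$ and $\delta(Q')=b$, put
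$$I(\tau)=\int Q\overline{Q'}\,e^{\tau f_0-\bar\tau\bar f_0}\chi ,\qquad\tau\in\CC .$$
Integration by parts with the Euler field shows that $(\tau\partial_\tau+a)I$ and $(\bar\tau\partial_{\bar\tau}+b)I$ decrease rapidly at infinity. Hence
\begin{equation}\label{E:bracket}
I(\tau)=\langle Q,Q'\rangle\,\tau^{-a}\bar\tau^{-b}+O(|\tau|^{-\infty}),
\end{equation}
for a constant $\langle Q,Q'\rangle$ that is zero unless $a-b\in\ZZ$. This bracket is multiplicative when $f_0$ is a sum of functions of separate variables.

Asymptotic expansions are converted into poles by the complex Mellin transform (see \cite{BM89}), through the identity
\begin{equation}\label{E:Mellin}
\int_\CC\tau^{z-1}\bar\tau^{z'-1}e^{\tau t-\bar\tau\bar t}\,d^2\tau=\pm\pi\,\frac{\Gamma(z)}{\Gamma(1-z')}\;t^{-z}\bar t^{-z'},\qquad z-z'\in\ZZ,
\end{equation}
where the sign is $+$ if $z=z'$. For instance, put $\gamma(\theta)=\Gamma(\theta)/\Gamma(1-\theta)$. For $f_0=w^a$ in one variable we get
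\begin{equation}\label{E:gamma}
\langle w^c,w^c\rangle=\frac\pi a\,\gamma\Big(\frac{c+1}a\Big).
\end{equation}

\begin{Lem}\label{Lem:expansion}
Let $f=f_0+P$, where all monomials of $P$ have weight $>1$. Let $\varphi$ be a test function supported near $0$, with Taylor series $\sum\varphi_{h,h'}h\overline{h'}$, where $h$ and $h'$ run over the monomials. If $a\notin\ZZ$ and $a-b\in\ZZ$, then $\int f^\lambda\bar f^{\lambda+a-b}\varphi$ has at most a simple pole at $\lambda=-a$. The residue is a non-zero multiple of
$$C_{a,b}=\sum_{h,h'}\varphi_{h,h'}\sum_{i,j\ge0}\frac{(-1)^j}{i!\,j!}\,\big\langle(hP^i)_{a+i},(h'P^j)_{b+j}\big\rangle .$$
\end{Lem}

\begin{proof}
By (\ref{E:Mellin}), it is enough to show that $\int e^{\tau f-\bar\tau\bar f}\varphi$ has the asymptotic expansion $\sum C_{a,b}\tau^{-a}\bar\tau^{-b}$. Put $f_c=f_0+cP$ for $0\le c\le1$. Let $\psi$ be a test function whose Taylor series has weights $\ge\rho$. Cut $\psi$ into pieces supported in weighted dyadic shells. On the shell of radius $t$, the rescaled phase $f_c/t$ is a small perturbation of $f_0$ and has no critical point. So this shell contributes $O\big(t^{2\delta(1)+\rho}(1+t|\tau|)^{-\infty}\big)$ to $\int e^{\tau f_c-\bar\tau\bar f_c}\psi$. The whole integral is therefore $O(|\tau|^{-2\delta(1)-\rho})$, uniformly in $c$.

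The $i$-th derivative with respect to $c$ multiplies the amplitude by $(\tau P-\bar\tau\bar P)^i$, and so gains a factor $|\tau|^{-i\varepsilon}$ for a fixed $\varepsilon>0$. Hence we may expand in $c$ by Taylor's formula, and replace $\varphi$ by $\chi$ times a Taylor polynomial, with errors of arbitrarily high order. The terms of the expansion are given by (\ref{E:bracket}).
\end{proof}

\begin{Thm}\label{Thm:converse}
Let $V\subset\PP^{e+1}$ be a smooth hypersurface over $k$, with $e\ge1$, and let $v\in H^e_{\dR}(V/k)$ be a non-zero primitive class. There exist a polynomial $f$ over $k$, with an isolated singularity at $0$, and a rational number $\alpha$, such that on a neighbourhood of $0$ we have $\omega=\nu=1$ at $-\alpha$ and
$$\Res_{\lambda=-\alpha}\int|f|^{2\lambda}\,\square=C\Big(\int_Vv\wedge\bar v\Big)\delta_0,\qquad C\ne0 .$$
Hence, if \textup{(C)} holds over $k$, then $\int_Vv\wedge\bar v\ne0$.
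\end{Thm}

\begin{proof}
Let $V=\{G(x_0,\dots,x_{e+1})=0\}$ have degree $d\ge2$, and give each $x_i$ the weight $1/d$. Let $\Omega=\sum(-1)^ix_i\,dx_0\wedge\dots\wedge\widehat{dx_i}\wedge\dots\wedge dx_{e+1}$. For a homogeneous polynomial $A$ with $\delta(A)=a\in\NN^*$, put
$$\res A=(-1)^a(a-1)!\,\Res_V\frac{A\,\Omega}{G^a}.$$

\begin{Lem}\label{Lem:cup}
There is a constant $\kappa\ne0$ such that the bracket of $f_0=G$ satisfies
$$\langle A,A'\rangle=\kappa\,(-1)^{\delta(A')}\int_V\res A\wedge\overline{\res A'} .$$
\end{Lem}

\begin{proof}
Differentiating (\ref{E:bracket}) gives $\langle GA,A'\rangle=-\delta(A)\langle A,A'\rangle$ and $\langle A,GA'\rangle=\delta(A')\langle A,A'\rangle$. The right hand side of the lemma behaves in the same way, so we may assume $\delta(A)=\delta(A')=a$. By (\ref{E:Mellin}), the coefficient of $(\lambda+a)^{-2}$ in $\int|G|^{2\lambda}A\overline{A'}\chi$ is $(-1)^{a-1}\langle A,A'\rangle/(a-1)!^2$. Integrating first along the lines through $0$, we see that it is also a fixed non-zero multiple of
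$$\Res_{\sigma=0}\int_{\PP^{e+1}}\|G\|^{2\sigma}\,\eta\wedge\bar\eta',\qquad\eta=\frac{A\,\Omega}{G^a},\quad\eta'=\frac{A'\Omega}{G^a}.$$
Since $V$ is smooth, integrals of this kind have only simple poles. By Stokes' formula, the residue is then unchanged if we add to $\eta$ or $\eta'$ the differential of a $C^\infty$ form with poles along $V$. So we may replace $\eta$ and $\eta'$ by closed $C^\infty$ forms with logarithmic poles. For these the residue is a fixed non-zero multiple of $\int_V\Res\eta\wedge\overline{\Res\eta'}$.
\end{proof}

{\it End of proof of Theorem \ref{Thm:converse}.}
By Griffiths \cite{Gr} we can write
$$v=\sum_{I=0}^{M-1}c_I\res A_I,$$
with $c_I\in k$ and with monomials $A_I$ such that $\delta(A_I)\in\NN^*$. We add new variables, so that all the $A_I$, and nothing else, appear at the same exponent $\alpha$.

Put $D=dM$. Choose an integer $n_0>\max\deg A_I$ and put $J=M(e+2)+Dn_0$. For each $j\in\ZZ/J$ choose a prime $a_j>D+1$ with $a_j\equiv-1\pmod D$, these primes being distinct. Introduce variables $w_j$ of weight $1/a_j$, and put
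$$f_0=G(x)+\sum_jw_j^{a_j},\qquad T_j=w_j^{(a_j+1)/D},\qquad T=\prod_jT_j .$$
The monomial $T_j$ has weight $1/D+1/(Da_j)$.

For each $I$, cut the circle $\ZZ/J$ into consecutive arcs, starting at the point $I$. Take first $\deg A_I$ arcs of length $D-M$, and then arcs of length $D$. This is possible because $\deg A_I+e+2=d\,\delta(A_I)$, and the number of arcs is
$$n_I=n_0+\delta(A_I).$$
To each arc attach the product of the $T_j$ over its points. Multiply the monomials of the short arcs by the $\deg A_I$ linear factors of $A_I$, one each, and multiply the monomial of the first arc by $c_I$. The product of the $n_I$ terms so obtained is $c_IA_IT$. Let $P$ be the sum of all these terms, for all $I$. The term attached to an arc has weight $1+\sum1/(Da_j)$, where $j$ runs over the arc. Put
$$f=f_0+P,\qquad\alpha=\delta(1)+\sum_j\frac1{Da_j},$$
where $\delta$ now refers to all the variables. Since $D\alpha=M(e+2)+\sum_j(D+1)/a_j$, the number $\alpha$ is not an integer.

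We determine $(hP^i)_{\alpha+i}$ for a monomial $h=x^\beta\prod w_j^{b_j}$. Consider a product of $i$ terms of $P$ whose arcs cover the point $j$ exactly $m_j$ times. It contributes if and only if
$$M|\beta|+\sum_j\frac{Db_j+m_j-1}{a_j}=0 .$$
The $a_j$ are distinct primes, so each fraction is an integer. Its numerator is $\ge-1$, so this integer is $\ge0$. Hence all terms vanish, which means that $h=1$ and that the arcs tile the circle. An arc of the $I$-th family starts at a point congruent to $I$ modulo $M$, and its length is a multiple of $M$. So consecutive arcs of a tiling belong to the same family, and the tiling is one of the $M$ that we constructed. Thus
$$\frac1{i!}(P^i)_{\alpha+i}=\sum_{I:\,n_I=i}c_IA_IT,\qquad(hP^i)_{\alpha+i}=0\ \text{ for }h\ne1 .$$

The bracket $\langle T,T\rangle$ of $\sum w_j^{a_j}$ is not zero, by (\ref{E:gamma}). Lemmas \ref{Lem:expansion} and \ref{Lem:cup} now give
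\begin{align*}
C_{\alpha,\alpha}&=\varphi(0)\,\langle T,T\rangle\sum_{I,I'}(-1)^{n_{I'}}c_I\bar c_{I'}\langle A_I,A_{I'}\rangle\\
&=(-1)^{n_0}\kappa\,\langle T,T\rangle\,\varphi(0)\int_Vv\wedge\bar v .
\end{align*}
This is the formula for the residue, on a neighbourhood of $0$ in which $\{f=0\}$ has no other singular point.

The monodromy of a semi-quasi-homogeneous singularity has finite order, and $\alpha\notin\ZZ$. Hence $N\Psi=0$, and $\omega=\nu\le1$. To see that $u\ne0$, choose a monomial $A'$ with $\int_Vv\wedge\overline{\res A'}\ne0$. Take $\varphi=\overline{A'T}\chi$ and $b=\delta(A'T)$, so that $\alpha-b\in\ZZ$. Then
$$C_{\alpha,b}=\langle T,T\rangle\sum_Ic_I\langle A_I,A'\rangle\ne0 .$$
So $f^s\,\overline{f^{s+\alpha-b}}$ has a pole at $-\alpha$, and $u\ne0$ by (\ref{E:nopole}).
\end{proof}

\section{Examples}

\begin{Ex}
$n=3$, $g=z$ and
$$f=x^{16}+y^{16}+z^{12}+x^5y^6z^4+\xi\,x^3y^3z^8,\qquad\xi\in\CC .$$
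Near $0$, the oblique line $12\lambda+\mu+3=0$ is polar for $\int|f|^{2\lambda}|g|^{2\mu}\square$ if and only if
\begin{equation}\label{E:circle}
4|\xi|^2\,\gamma(1/4)^2\ne\gamma(11/16)\,\gamma(13/16).
\end{equation}
The same condition decides whether $-1/4$ is a pole of $\int|f|^{2\lambda}\square$. For this last pole, $\omega=\nu=1$ whenever $\xi$ is transcendental. So the bound $n-1$ in Theorem \ref{Thm:high} cannot be lowered, even if $\omega=\nu$, and Theorem \ref{Thm:main} needs a hypothesis on $k$.
\end{Ex}

\begin{proof}
The weights are $(3,3,4)/48$, so $\delta(1)=10/48$. The monomials $m_1=x^5y^6z^4$ and $m_2=x^3y^3z^8$ have weights $49/48$ and $50/48$. For real $\mu\ge0$, Lemma \ref{Lem:expansion} holds with the extra factor $|z|^{2\mu}$, all exponents being increased by $\mu/12$. Indeed, the integrations by parts in its proof can be done with vector fields tangent to $\{z=0\}$.

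At $a=b=1/4+\mu/12$ the only contributions come from $h=h'=1$, with the terms $\xi m_2$ and $m_1^2/2$. These are orthogonal, because $\langle x^3,x^{10}\rangle=0$. By (\ref{E:gamma}),
$$C_{a,a}=\frac{\pi^3\varphi(0)}{16^2\cdot12}\,\gamma\Big(\frac{9+\mu}{12}\Big)\Big(\frac14\,\gamma(11/16)\,\gamma(13/16)-|\xi|^2\gamma(1/4)^2\Big).$$
This proves the first two assertions. For the single function $f$ we have $N\Psi=0$, so $\omega=\nu=1$ when (\ref{E:circle}) holds. All transcendental values of $\xi$ are conjugate under $\operatorname{Aut}(\CC)$, so they give the same $\omega$ and $\nu$. Some of them satisfy (\ref{E:circle}) and some do not.
\end{proof}

\begin{Ex}
Fix $d\ge3$ and $e\ge1$. Let $\Sigma$ be the set of $a\in\{1,\dots,d-1\}^{e+2}$ such that $d$ divides $|a|=\sum a_i$. If (C) holds over $\Qbar$, then
$$\sum_{a\in\Sigma}(-1)^{|a|/d}\rho_a\prod_i\gamma(a_i/d)\ne0$$
for all real algebraic numbers $\rho_a\ge0$ that are not all zero. The smallest case, $d=3$ and $e=1$, is already the transcendence of $\Gamma(1/3)^2/\pi$, which is known from Chudnovsky's theorem \cite{Chu}.
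\end{Ex}

\begin{proof}
Take $G=\sum x_i^d$. The classes $\res\big(\prod x_i^{a_i-1}\big)$, $a\in\Sigma$, form a basis of the primitive cohomology. Apply Theorem \ref{Thm:converse} to the class $v$ with coordinates $\sqrt{\rho_a}$ in this basis. By Lemma \ref{Lem:cup} and (\ref{E:gamma}), the basis is orthogonal and $\int_Vv\wedge\bar v$ is a non-zero multiple of the sum above.
\end{proof}

\begin{thebibliography}{99}

\bibitem{An} Y. Andr\'e, \emph{Une introduction aux motifs}, Panoramas et Synth\`eses 17, Soc. Math. France, 2004.

\bibitem{B84} D. Barlet, \emph{Contribution effective de la monodromie aux d\'eveloppements asymptotiques}, Ann. Sci. \'Ecole Norm. Sup. 17 (1984), 293--315.

\bibitem{BM89} D. Barlet and H.-M. Maire, \emph{Asymptotic expansion of complex integrals via Mellin transform}, J. Funct. Anal. 83 (1989), 233--257.

\bibitem{BM09} D. Barlet and H.-M. Maire, \emph{Oblique poles of $\int_X|f|^{2\lambda}|g|^{2\mu}\square$}, arXiv:0901.3070.

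\bibitem{BC} J.-B. Bost and F. Charles, \emph{Some remarks concerning the Grothendieck period conjecture}, J. Reine Angew. Math. 714 (2016), 175--208.

\bibitem{BD} F. Brown and C. Dupont, \emph{Single-valued integration and double copy}, J. Reine Angew. Math. 775 (2021), 145--196.

\bibitem{BSZ} N. Budur, Q. Shi and H. Zuo, \emph{Polar loci of multivariable archimedean zeta functions}, arXiv:2504.10051.

\bibitem{Ch} Q. Chen, \emph{Limits of Hodge structures via holonomic D-modules}, arXiv:2103.03983.

\bibitem{Chu} G. V. Chudnovsky, \emph{Contributions to the theory of transcendental numbers}, Amer. Math. Soc., 1984.

\bibitem{DLY} D. Davis, A. C. L\H orincz and R. Yang, \emph{Archimedean zeta functions, singularities, and Hodge theory}, arXiv:2412.07849.

\bibitem{Gr} P. Griffiths, \emph{On the periods of certain rational integrals I, II}, Ann. of Math. 90 (1969), 460--541.

\bibitem{GN} F. Guill\'en and V. Navarro Aznar, \emph{Sur le th\'eor\`eme local des cycles invariants}, Duke Math. J. 61 (1990), 133--155.

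\bibitem{Gy} A. Gyoja, \emph{Bernstein--Sato's polynomial for several analytic functions}, J. Math. Kyoto Univ. 33 (1993), 399--411.

\bibitem{Lo} F. Loeser, \emph{Quelques cons\'equences locales de la th\'eorie de Hodge}, Ann. Inst. Fourier 35 (1985), 75--92.

\bibitem{LY} A. C. L\H orincz and R. Yang, \emph{Filtrations on $\D$-modules and multiplicities of roots of Bernstein--Sato polynomials}, arXiv:2609.05215.

\bibitem{Sab} C. Sabbah, \emph{Proximit\'e \'evanescente I, II}, Compositio Math. 62 (1987), 283--328, and 64 (1987), 213--241.

\bibitem{SS} C. Sabbah and C. Schnell, \emph{The MHM project}, book in preparation, available from the first author's web page.

\bibitem{Sai} M. Saito, \emph{Modules de Hodge polarisables}, Publ. Res. Inst. Math. Sci. 24 (1988), 849--995.

\end{thebibliography}

\end{document}
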